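\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\def\ZZ{\mathbf Z}
\def\QQ{\mathbf Q}
\def\RR{\mathbf R}
\def\kk{\mathbf k}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dlog}{dlog}
\let\epsilon\varepsilon

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title[The Hilbert function of a valuation]{On the Hilbert function of a valuation: defect, different and log discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
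\subjclass[2020]{13A18, 12J20, 13D40, 14B05}

\begin{abstract}
Suppose that $\nu$ is a valuation of rank one which dominates a Noetherian local domain $A$. The graded ring $\gr_\nu(A)$ is usually not Noetherian, and generators for it are known in few cases. We show that its Hilbert function nevertheless computes the basic invariants of ramification theory and of birational geometry, in every dimension and characteristic.

For a finite separable extension to which $\nu$ extends uniquely, the ratio of the two Hilbert functions tends to $ef\delta$. The graded rings therefore determine the defect $\delta$. For a hypersurface $A[z]/(f(z))$, the next term in the ratio of the Poincar\'e series gives the logarithmic different, and after a birational extension of $A$ the uniqueness assumption can be dropped. If $A$ is the local ring of a closed point on a normal variety of dimension $n$, we prove a Riemann--Roch formula with error $o(\gamma^{n-1})$ for the Hilbert function, whose second coefficient is given by the log discrepancy of $\nu$. In particular, in a given dimension the semigroup of a rational valuation determines its log discrepancy. No finite generation is assumed, and no form of resolution of singularities is used in positive characteristic.
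\end{abstract}

\maketitle

\section{Introduction}

A valuation $\nu$ which dominates a local domain $A$ defines a filtration of $A$, and so a degeneration of $A$ to a graded ring $\gr_\nu(A)$. If $\nu$ is rational, that is, if its residue field is that of $A$, this graded ring is essentially the algebra of the semigroup $S^A(\nu)=\nu(A\setminus\{0\})$. Teissier \cite{T} proposed to approach local uniformization through this degeneration. Behind the proposal lies the expectation that the semigroup retains what matters about the blowing ups along $\nu$ and about the ramification of $\nu$ in finite extensions.

For regular local rings of dimension two, the expectation is supported by an explicit theory of generating sequences (\cite{Sp}, \cite{FJ}, \cite{CP}). Cutkosky, Mourtada and Teissier \cite{CMT} constructed generating sequences for extensions $\omega$ of $\nu$ to a hypersurface $A[z]/(f(z))$. In rank one, and in the absence of defect, they obtained a finite extension of graded rings after blowing up $A$. They also drew attention to a puzzle. The degree of the extension of the quotient fields of the graded rings is $e(\omega/\nu)f(\omega/\nu)$, with no contribution from the defect $\delta(\omega/\nu)$. Yet in dimension two the defect obstructs finite generation \cite{C2}. Where, then, is the defect recorded?

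In this paper we answer this question for valuations of rank one, in all dimensions. We also show that the graded ring records the log discrepancy, which measures the growth of the Jacobian under blowing ups along $\nu$. We do not construct generating sequences, and we do not prove local uniformization. Instead we count elements.

\medskip
Here is a more precise description of the results. Let $A$ be a Noetherian local domain with quotient field $K$, dominated by a valuation $\nu$ with value group $G_\nu\subset\RR$. Let $\cP_\gamma$ be the ideal of elements of $A$ of value at least $\gamma$. The Hilbert function and the Poincar\'e series of $\nu$ are
$$
H_{A,\nu}(\gamma)=\ell(A/\cP_\gamma),\qquad Q_{A,\nu}(t)=\sum_\gamma \ell\big(\gr_\nu(A)_\gamma\big)e^{-t\gamma}\quad(t>0).
$$
If $\nu$ is rational, $H_{A,\nu}(\gamma)$ is the number of elements of $S^A(\nu)$ which are less than $\gamma$.

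Let $B$ be a domain, finite over $A$, whose quotient field is separable over $K$ and carries a unique extension $\omega$ of $\nu$. We prove in Theorem \ref{ThmDefect} that, with lengths taken over $A$,
\begin{equation}\label{I1}
\lim_{\gamma\to\infty}\frac{H_{B,\omega}(\gamma)}{H_{A,\nu}(\gamma)}=e(\omega/\nu)f(\omega/\nu)\delta(\omega/\nu).
\end{equation}
For rational valuations this says that \emph{the index of the value groups is $e$, while the index of the value semigroups is $e\delta$}. If $B=A[z]/(f(z))$, we obtain one more term:
\begin{equation}\label{I2}
\frac{Q_{B,\omega}(t)}{Q_{A,\nu}(t)}=ef\delta\left(1-\frac{\omega(f'(z))-d(\omega/\nu)}{2}\,t+o(t)\right)\qquad(t\to0).
\end{equation}
Here $d(\omega/\nu)$ is the logarithmic different. For an Artin--Schreier defect extension, it vanishes exactly when the extension is independent in the sense of Kuhlmann (\cite{K}, \cite[Section 5]{KR}). These formulas hold whatever the growth of $H_{A,\nu}$, which can be very irregular \cite{CDK}. Theorem \ref{ThmHyp} removes the uniqueness assumption after a birational extension of $A$. Theorem \ref{ThmFG} shows that finite generation of the graded extension excludes defect, which gives the converse of \cite[Corollary 11.2]{CMT}.

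Our main theorem concerns a single valuation. Let $A$ be the local ring of a closed point on a normal variety of dimension $n\ge2$ over an algebraically closed field. The leading term of $H_{A,\nu}$ is given by the volume $\vol(\nu)$, introduced in \cite{ELS}, whose existence as a limit is proved in general in \cite{C1}. We show in Theorem \ref{ThmRR} that if the log discrepancy $\ld(\nu)$ is finite, then $\vol(\nu)>0$ and
\begin{equation}\label{I3}
H_{A,\nu}(\gamma)=\frac{\vol(\nu)}{n!}\left(\gamma+\frac{\ld(\nu)-g}{2}\right)^n+o(\gamma^{n-1})\qquad(\gamma\in G_\nu).
\end{equation}
Here $g$ is the positive generator of $G_\nu$ if $\nu$ is discrete, and $g=0$ otherwise. If $\ld(\nu)$ is infinite, then either the volume is zero or the second coefficient is $+\infty$. So $n$ and the Hilbert function always determine $\ld(\nu)$. The existence of the second coefficient is also a new constraint on value semigroups, of the kind asked for in \cite{CT} and \cite{CDK}.

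We define the log discrepancy through the K\"ahler seminorm of Temkin \cite{Te}. On a $\QQ$-Gorenstein variety it is the usual one for divisorial and monomial valuations. On a smooth variety of characteristic zero it is that of Jonsson and Musta\c t\u a \cite{JM} for all valuations.

When $\nu$ comes from a grading of a finitely generated ring, (\ref{I3}) is a form of the classical Riemann--Roch theorem; see \cite{MSY} and \cite{CS} for irrational weights. For regular local rings of dimension two, the volume and the log discrepancy are given by explicit formulas in the values of a generating sequence \cite{FJ}. That finite log discrepancy implies positive volume is known on log terminal singularities of characteristic zero \cite{Li}. The point of (\ref{I3}) is that $\gr_\nu(A)$ need not be finitely generated, and $\nu$ need not be an Abhyankar valuation.

The proofs regard $\omega$ as a norm on a vector space over $K$. In the presence of defect this norm has no orthogonal basis. It does have almost orthogonal bases (compare \cite[Chapter 2]{BGR}), and these are enough for counting. This is developed in Sections \ref{SecH} and \ref{SecN}, and applied to ramification in Section \ref{SecD}.

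For (\ref{I3}) we apply the same idea to $A\subset A^{1/q}$, where the second Hilbert function is a rescaling of the first. Sections \ref{SecDiv} and \ref{SecLD} contain the preparations. Section \ref{SecU} gives an estimate which is uniform in the characteristic, so that it passes to characteristic zero. The use of divisors to control $A^{1/q}$ to second order goes back to the work of Huneke, McDermott and Monsky on Hilbert--Kunz functions \cite{HMM}. The relation between Frobenius and log discrepancies of general valuations appears in the work of Canton \cite{Ca}, and our analysis of towers of degree $p$ is in the spirit of \cite[Chapter 6]{GR}. The theorem is proved in Section \ref{SecRR}. Section \ref{SecEx} computes an example with defect, and shows that the hypotheses of (\ref{I1}) are needed.

Valuations are real valued and nontrivial, except in Example \ref{ExRank}. We write $R_\nu$ for the valuation ring of $\nu$, $m_A$ for the maximal ideal of $A$, and $\nu(m_A)$ for the least value of an element of $m_A$. A birational extension of $A$ is a local ring with quotient field $K$ which is essentially of finite type over $A$ and dominated by $\nu$. We abbreviate $\gamma^j/j!$ to $\gamma^{[j]}$.

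\section{Hilbert functions along a valuation}\label{SecH}

In Sections \ref{SecH}--\ref{SecD}, $A$ is a Noetherian local domain of dimension $n\ge1$ with quotient field $K$, and $\nu$ is a valuation of $K$ which dominates $A$. We have $m_A^l\subset\cP_\gamma$ when $l\nu(m_A)\ge\gamma$. Hence $S^A(\nu)$ has only finitely many elements below any bound. For a finitely generated $A$-module $N$, put
$$
H_N(\gamma)=\ell(N/\cP_\gamma N),\qquad Q_N(t)=t\int_{\RR}H_N(\gamma)e^{-t\gamma}\,d\gamma .
$$
Then $H_N(\gamma)=0$ for $\gamma\le0$, and $H_N(\gamma)=O(\gamma^{\dim N})$. For $N=A$ these are the functions $H_{A,\nu}$ and $Q_{A,\nu}$ of the introduction. An exact sequence $N'\to N\to N''\to0$ gives
\begin{equation}\label{sub}
H_N\le H_{N'}+H_{N''}.
\end{equation}
For $0\ne x\in A$ we have $(\cP_\gamma:x)=\cP_{\gamma-\nu(x)}$, and so
\begin{equation}\label{princ}
H_{A/(x)}(\gamma)=H_A(\gamma)-H_A(\gamma-\nu(x)),\qquad Q_{A/(x)}=(1-e^{-t\nu(x)})Q_A .
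\end{equation}
It follows that for $c\in S^A(\nu)$, the difference $H_A(\gamma+c)-H_A(\gamma)$ is nondecreasing in $\gamma$. Thus for every positive integer $j$,
\begin{equation}\label{convex}
\frac{H_A(\gamma)-H_A(\gamma-jc)}{j}\le H_A(\gamma+c)-H_A(\gamma)\le\frac{H_A(\gamma+jc)-H_A(\gamma)}{j}.
\end{equation}

Let $\hat K$ be the completion of $K$ for $\nu$. The inclusion $A\subset\hat K$ extends by continuity to the $m_A$-adic completion of $A$. Let $\overline A$ be the image. It is a complete Noetherian local domain, dominated by the extension of $\nu$. Since $A$ is dense in $\overline A$, the two rings have the same Hilbert function.

\begin{Lemma}\label{slow}
For every real number $c$, $H_A(\gamma+c)/H_A(\gamma)\to1$ as $\gamma\to\infty$.
\end{Lemma}

\begin{proof}
Replacing $A$ with $\overline A$, we may assume that $A$ is a complete domain. By \cite[Theorem A and Lemma 4.1]{KMQSY}, there is then a constant $C$ such that $\ell(A/I^2)\le C\ell(A/I)$ for all $m_A$-primary ideals $I$. Since $\cP_\gamma^2\subset\cP_{2\gamma}$, we get $H_A(2\gamma)\le CH_A(\gamma)$. For $0<c\in S^A(\nu)$, take $j=\lfloor\gamma/c\rfloor$ in (\ref{convex}). This gives $H_A(\gamma+c)-H_A(\gamma)\le CH_A(\gamma)/j$. The general case follows since $H_A$ is nondecreasing.
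\end{proof}

We will use the following case of \cite[Theorem 1.1]{C1}. If $R$ is an excellent local domain of dimension $d\ge1$ and $(I_i)$ is a graded family of $m_R$-primary ideals, then $\ell(R/I_i)/i^d$ converges. In particular, if $A$ is excellent, then
$$
\vol(\nu)=\lim_{\gamma\to\infty}H_A(\gamma)/\gamma^{[n]}
$$
exists.

\begin{Lemma}\label{incr}
Suppose that $A$ is excellent. Then for $c\in G_\nu$,
$$
H_A(\gamma+c)-H_A(\gamma)=c\vol(\nu)\gamma^{[n-1]}+o(\gamma^{n-1}).
$$
If $G_\nu$ is dense in $\RR$, this holds for all real $c$, uniformly on bounded sets.
\end{Lemma}

\begin{proof}
For $c\in S^A(\nu)$, take $j=\lfloor\epsilon\gamma\rfloor$ in (\ref{convex}), divide by $\gamma^{n-1}$, and let first $\gamma\to\infty$ and then $\epsilon\to0$. Every element of $G_\nu$ is a difference of two elements of $S^A(\nu)$. The last statement holds because the left side is nondecreasing in $c$.
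\end{proof}

\section{Norms, determinants and lattices}\label{SecN}

Let $E$ be a $K$-vector space of dimension $r$. A \emph{norm} on $E$ is a function $w:E\to\RR\cup\{\infty\}$, infinite only at $0$, such that $w(x+y)\ge\min\{w(x),w(y)\}$ and $w(ax)=\nu(a)+w(x)$ for $a\in K$. For a basis $b=(b_i)$, define
$$
w_b\Big(\sum a_ib_i\Big)=\min_i w(a_ib_i).
$$
We say that $w$ is \emph{diagonal} if $w=w_b$ for some $b$. For a basis $e$, put
$$
\Delta_w(e)=\sup_b\Big(\sum_i w(b_i)-\nu({\det}_e\,b)\Big),
$$
where $b$ runs through all bases. We have $\Delta_w(e')=\Delta_w(e)+\nu(\det_e e')$. We say that $w$ is \emph{nondegenerate} if $\Delta_w$ is finite.

If $w'\le w\le w'+\epsilon$, then $\Delta_{w'}\le\Delta_w\le\Delta_{w'}+r\epsilon$. If $w=w_b$, expansion of the determinant shows that $\Delta_w(b)=\sum w(b_i)$. For every basis $b$,
$$
w_b\le w\le w_b+\Delta_w(b)-\sum_i w(b_i).
$$
To obtain the second inequality at $x=\sum a_ib_i$, use in the definition of $\Delta_w(b)$ the basis in which $b_i$ is replaced with $x$, for each $i$ with $a_i\ne0$. So the following are equivalent: $w$ is nondegenerate; $w-w_b$ is bounded for every $b$; $w-w_b$ is bounded for some $b$; for each $\epsilon>0$ there is a basis $b$ with $w\le w_b+\epsilon$.

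A \emph{lattice} is a finitely generated $A$-submodule $M$ which spans $E$. Put
$$
M_\gamma=\{x\in M\mid w(x)\ge\gamma\},\qquad H_{M,w}(\gamma)=\ell(M/M_\gamma),
$$
and $Q_{M,w}(t)=t\int_\RR H_{M,w}(\gamma)e^{-t\gamma}d\gamma$. For $F=\bigoplus Ab_i$ we have
\begin{equation}\label{diag}
H_{F,w_b}(\gamma)=\sum_iH_A(\gamma-w(b_i)),\qquad Q_{F,w_b}=\sum_ie^{-tw(b_i)}Q_A .
\end{equation}

\begin{Lemma}\label{pair}
Suppose that $M'\subset M$ are lattices and that $w\ge-c$ on $M$. Then
$$
0\le H_{M,w}(\gamma)-H_{M',w}(\gamma)\le H_{M/M'}(\gamma+c).
$$
If $M$ is free and $w$ is nondegenerate, then $Q_{M,w}-Q_{M',w}=(1+O(t))Q_{M/M'}$ as $t\to0$.
\end{Lemma}

\begin{proof}
The difference of the Hilbert functions is $\ell(M/(M'+M_\gamma))$, and $\cP_{\gamma+c}M\subset M_\gamma$. Under the extra assumptions we also have $M_\gamma\subset\cP_{\gamma-c'}M$ for some constant $c'$. The difference is then at least $H_{M/M'}(\gamma-c')$, and we integrate.
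\end{proof}

\begin{Proposition}\label{lattice}
Suppose that $M$ is a lattice and that $w$ is nondegenerate.
\begin{enumerate}
\item[1)] $H_{M,w}(\gamma)/H_A(\gamma)\to r$ as $\gamma\to\infty$.
\item[2)] If $M$ is free with basis $e$, then $Q_{M,w}(t)/Q_A(t)=r-\Delta_w(e)t+o(t)$ as $t\to0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Placing $M$ between two free lattices and using (\ref{diag}), we find a constant $c$ with $rH_A(\gamma-c)\le H_{M,w}(\gamma)\le rH_A(\gamma+c)$. So 1) follows from Lemma \ref{slow}.

We now prove 2). For an $r\times r$ matrix $U$ over $A$ with $\det U\ne0$, put
$$
\lambda_U(t)=\frac{Q_{A^r/UA^r}(t)}{tQ_A(t)}.
$$
The module $A^r/UA^r$ is a quotient of $(A/(\det U))^r$, so $\lambda_U$ is bounded by (\ref{princ}). Apply Lemma \ref{pair} to the three pairs in $UU'A^r\subset UA^r\subset A^r$, with any diagonal norm. We obtain
$$
\lambda_{UU'}=\lambda_U+\lambda_{U'}+O(t).
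$$
Every element of ${\rm GL}_r(K)$ has the form $x^{-1}U$ with $x\in A$, and scalars are central. Hence $\lambda$ extends to a homomorphism from ${\rm GL}_r(K)$ to the additive group of germs of functions of $t$, taken modulo $O(t)$. This group is Abelian and $K$ is infinite, so $\lambda$ vanishes on the commutator subgroup ${\rm SL}_r(K)$. We may therefore replace $U$ with the diagonal matrix with entries $\det U,1,\ldots,1$. By (\ref{princ}),
$$
\lambda_U(t)=\nu(\det U)+O(t).
$$

Suppose that $w=w_b$. After scaling $b$ we have $M\subset F=\bigoplus Ab_i$. By (\ref{diag}) and Lemma \ref{pair},
$$
Q_{M,w}/Q_A=r-t\sum_iw(b_i)-t\nu({\det}_b\,e)+O(t^2)=r-t\Delta_w(e)+O(t^2).
$$
In general, choose $b$ with $w_b\le w\le w_b+\epsilon$. Then $e^{-\epsilon t}Q_{M,w_b}\le Q_{M,w}\le Q_{M,w_b}$ and $|\Delta_w(e)-\Delta_{w_b}(e)|\le r\epsilon$. Since $\epsilon$ is arbitrary, 2) follows.
\end{proof}

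\section{The defect and the different}\label{SecD}

Let $L$ be a finite separable extension of $K$, let $\omega$ be an extension of $\nu$ to $L$, and let $\hat L$ be the completion of $L$. In rank one, a separable polynomial has the same factorization over the Henselization $K^h$ and over $\hat K$ (\cite[Lemma 6.4]{CMT}). By the definition of the defect, we thus have
\begin{equation}\label{degree}
m:=[\hat L:\hat K]=e(\omega/\nu)f(\omega/\nu)\delta(\omega/\nu).
\end{equation}
The \emph{logarithmic different} is
$$
d(\omega/\nu)=\inf\{\nu(\Tr_{\hat L/\hat K}x)-\omega(x)\mid 0\ne x\in\hat L\}.
$$
It is nonnegative because conjugates over $\hat K$ have the same value. It is finite because the trace is not zero.

\begin{Lemma}\label{trace}
Suppose that $\omega$ is the unique extension of $\nu$ to $L$. Then $\omega$ is a nondegenerate norm on $L$, and for every basis $e$ of $L$ over $K$,
$$
2\Delta_\omega(e)=\nu(\disc e)-m\,d(\omega/\nu).
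$$
\end{Lemma}

\begin{proof}
We have $\hat L=L\otimes_K\hat K$. By density, $d=d(\omega/\nu)$ can be computed in $L$. Hence for $y\in L$,
\begin{equation}\label{dual}
\inf_{x\ne0}\big(\nu(\Tr xy)-\omega(x)\big)=\omega(y)+d .
\end{equation}
Let $b^*$ be the basis dual to $b$ for the trace form. The coordinates of $x$ in $b$ are the $\Tr(xb_i^*)$, and their values are at least $\omega(x)+\omega(b_i^*)$. So $\omega-\omega_b$ is bounded, and $\omega$ is nondegenerate.

Choose $b$ with $\omega\le\omega_b+\epsilon$. If we replace $\omega$ with $\omega_b$ on the left side of (\ref{dual}), we obtain the norm $w$ which is diagonal in $b^*$ and has $w(b_i^*)=-\omega(b_i)$. Thus $w-\epsilon\le\omega+d\le w$, and so
$$
|\Delta_\omega(b)+\Delta_\omega(b^*)+md|\le m\epsilon .
$$
The sum $\Delta_\omega(b)+\Delta_\omega(b^*)$ does not depend on $b$, so it is equal to $-md$. Finally, $\Delta_\omega(e)=\Delta_\omega(e^*)+\nu(\disc e)$.
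\end{proof}

\begin{Theorem}\label{ThmDefect}
Suppose that $\omega$ is the unique extension of $\nu$ to $L$, and that $B\subset L$ is a finite $A$-algebra with quotient field $L$. Then
$$
\lim_{\gamma\to\infty}\frac{H_{B,\omega}(\gamma)}{H_{A,\nu}(\gamma)}=e(\omega/\nu)f(\omega/\nu)\delta(\omega/\nu)=m.
$$
If moreover $B$ is a free $A$-module, then as $t\to0$,
$$
\frac{Q_{B,\omega}(t)}{Q_{A,\nu}(t)}=m-\frac{\nu(\disc(B/A))-m\,d(\omega/\nu)}{2}\,t+o(t).
$$
\end{Theorem}

\begin{proof}
The ring $B$ is a lattice in $L$, and $[L:K]=m$. Apply Proposition \ref{lattice} and Lemma \ref{trace}.
\end{proof}

\begin{Theorem}\label{ThmHyp}
Suppose that $f(z)\in A[z]$ is monic, and is irreducible and separable over $K$. Let $\omega$ be any extension of $\nu$ to $L=K[z]/(f(z))$, and let $\overline f$ be the minimal polynomial of $z\in\hat L$ over $\hat K$. Then there is a birational extension $A_0$ of $A$ such that for every birational extension $A_1$ of $A_0$, the ring $B_1=A_1[z]/(f(z))$ satisfies
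$$
\lim_{\gamma\to\infty}\frac{H_{B_1,\omega}(\gamma)}{H_{A_1,\nu}(\gamma)}=m,\qquad
\frac{Q_{B_1,\omega}(t)}{Q_{A_1,\nu}(t)}=m\left(1-\frac{\omega(\overline f{}'(z))-d(\omega/\nu)}{2}\,t+o(t)\right).
$$
Here lengths are taken over $A_1$. If $\omega$ is the unique extension of $\nu$, then $\overline f=f$ and we can take $A_0=A$.
\end{Theorem}

\begin{proof}
The coefficients of $\overline f$ lie in $K^h$ and are integral over $R_\nu$, so they lie in the Henselization of $R_\nu$. This ring is the direct limit of the Henselizations of the birational extensions of $A$. So the coefficients come from $A_0^h$ for some $A_0$. Since $A_0^h$ and $A_0$ have the same completion, they lie in $\overline A_0\subset\overline A_1$.

The ring $B'=\overline A_1[z]\subset\hat L$ is then free of rank $m$ over $\overline A_1$. The quotient fields of $\overline A_1$ and $B'$ have completions $\hat K$ and $\hat L$, so the extension of the valuation between them is unique. The discriminant has value $m\,\omega(\overline f{}'(z))$. Apply Theorem \ref{ThmDefect} to $\overline A_1\subset B'$. As $A_1$ is dense in $\overline A_1$ and $B_1$ is dense in $B'$, the Hilbert functions are those of the statement.
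\end{proof}

The next theorem holds on every model, without a birational extension. In dimension two, results of this kind are due to Cutkosky \cite{C2}.

\begin{Theorem}\label{ThmFG}
Suppose that $A\subset B\subset R_\omega$, that $B$ has quotient field $L$, and that $\gr_\omega(B)$ is a finitely generated $\gr_\nu(A)$-algebra. Then $\delta(\omega/\nu)=1$.
\end{Theorem}

\begin{proof}
Choose $\xi_1,\ldots,\xi_s\in B$ whose initial forms generate the algebra. Let $b_1=1,b_2,\ldots,b_{ef}$ be the products of elements representing $G_\omega/G_\nu$ with lifts of a basis of the residue field extension. Let $W$ be their span over $K$. Then $\omega=\omega_b$ on $W$, and for each nonzero $x\in L$ there is $u\in W$ with $\omega(x-u)>\omega(x)$. So there is $\epsilon>0$ such that the set
$$
\Sigma=\{x\in L\mid\omega(x-u)\ge\omega(x)+\epsilon\mbox{ for some }u\in W\}
$$
contains the finitely many products $\xi_ib_j$.

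The set $\Sigma$ contains $1$ and is stable under multiplication by $K$. Since $\omega=\omega_b$ on $W$, it is also stable under multiplication by each $\xi_i$. Let $0\ne x\in B$. The semigroup $S^B(\omega)$ has finitely many elements below $\omega(x)+\epsilon$. So $x$ is a finite sum of terms $a\xi^\alpha$, with $a\in A$ and value at least $\omega(x)$, plus an element of value at least $\omega(x)+\epsilon$. Thus $B\subset\Sigma$, and $L=KB\subset\Sigma$.

By iteration, $W$ is dense in $L$. Hence the $b_j$ span $\hat L$ over $\hat K$, and $\delta(\omega/\nu)=1$ by (\ref{degree}).
\end{proof}

Together with \cite[Corollary 11.2]{CMT}, this shows that under the hypotheses of \cite[Theorem 8.2]{CMT}, the extension has no defect if and only if $\gr_\omega(A_1[z]/(f(z)))$ is finitely generated over $\gr_\nu(A_1)$ for some birational extension $A_1$.

\section{The value of a Weil divisor}\label{SecDiv}

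In Sections \ref{SecDiv}--\ref{SecRR}, $X$ is a normal variety of dimension $n\ge2$ over an algebraically closed field $\kk$, $P$ is a closed point of $X$, and $A=\cO_{X,P}$. We may and do assume that $X$ is projective. As before, $\nu$ is a valuation of $K$ which dominates $A$.

For a prime ideal $\mathfrak p$ of height one in $A$, the limit
$$
\sigma(\mathfrak p)=\lim_{\gamma\to\infty}H_{A/\mathfrak p}(\gamma)/\gamma^{[n-1]}
$$
exists by the theorem of \cite{C1} recalled in Section \ref{SecH}. Extend $\sigma$ additively to the Weil divisors of $X$, giving the value $0$ to prime divisors which do not pass through $P$. For a finitely generated torsion module $N$, let $\dv N=\sum\ell(N_{\mathfrak p})\mathfrak p$.

\begin{Lemma}\label{weil}
For every finitely generated torsion module $N$,
$$
H_N(\gamma)\le\sigma(\dv N)\gamma^{[n-1]}+o(\gamma^{n-1}).
$$
For every $0\ne x\in K$, we have $\sigma(\dv x)=\vol(\nu)\nu(x)$.
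\end{Lemma}

\begin{proof}
The first statement follows from (\ref{sub}) and a prime filtration of $N$. Consider the homomorphism $\phi(x)=\sigma(\dv x)-\vol(\nu)\nu(x)$. By the first statement, (\ref{princ}) and Lemma \ref{incr}, we have $\phi\ge0$ on $A\setminus\{0\}$.

Suppose that $x\in A$ has a reduced divisor $\sum\mathfrak p_i$. The cokernel of $A/(x)\to\bigoplus A/\mathfrak p_i$ has dimension at most $n-2$. So (\ref{sub}) gives $\phi(x)\le0$, and hence $\phi(x)=0$.

Every prime $\mathfrak p$ of height one contains such an element. Indeed, let $Z\subset X$ be the corresponding prime divisor. The hypersurface sections of sufficiently large degree which contain $Z$ define an immersion of $X\setminus Z$. A general one has order one along $Z$, and is smooth on $X_{\rm reg}\setminus Z$ by Bertini's theorem.

Since $A$ is normal, any nonzero $x\in A$ therefore divides a product $x'$ of elements with reduced divisors. From $0=\phi(x')=\phi(x)+\phi(x'/x)$ we get $\phi(x)=0$.
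\end{proof}

If $\vol(\nu)>0$, we define the value of a Weil divisor by $\nu(D)=\sigma(D)/\vol(\nu)$. By the lemma, this is the usual value when $D$ is $\QQ$-Cartier at $P$.

\section{The log discrepancy and the Frobenius map}\label{SecLD}

We call $y=(y_1,\ldots,y_n)\in K^n$ a \emph{coordinate system} if $dy=dy_1\wedge\cdots\wedge dy_n$ is not zero, and we put $\dlog y=dy/(y_1\cdots y_n)$. Let $v$ be a valuation of $K$ which is trivial on $\kk$. For $0\ne\eta\in\Omega^n_{K/\kk}$, define
$$
\kappa_v(\eta)=\sup_y\,v(\eta/\dlog y)\in\RR\cup\{+\infty\}.
$$
This is the K\"ahler seminorm of \cite{Te}, written additively. We have $\kappa_v(x\eta)=v(x)+\kappa_v(\eta)$ and $\kappa_v(\dlog y)\ge0$. In particular, finiteness of $\kappa_v$ does not depend on $\eta$.

The \emph{log discrepancy} of $\nu$ is $+\infty$ if $\kappa_\nu$ is infinite. Otherwise it is
\begin{equation}\label{ld}
\ld(\nu)=\kappa_\nu(\eta)-\nu(\dv\eta),
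\end{equation}
which does not depend on $\eta$. If $A$ is $\QQ$-Gorenstein, the last term has its usual meaning. In general we use the value of Section \ref{SecDiv}; Theorem \ref{ThmRR} will show that $\vol(\nu)>0$ when $\kappa_\nu$ is finite. If $A$ is regular with parameters $x_1,\ldots,x_n$, the definition reads
$$
\ld(\nu)=\sup_y\Big(\sum_i\nu(y_i)-\nu\big(\det(\partial y_i/\partial x_j)\big)\Big).
$$

\begin{Lemma}\label{euler}
Suppose that $v(y_i\,\partial a/\partial y_i)\ge v(a)-\epsilon$ for all $i$ and all $a\in K$. Then $\kappa_v(\dlog y)\le n\epsilon$.
\end{Lemma}

\begin{proof}
For any coordinate system $y'$, the quotient $\dlog y'/\dlog y$ is the determinant of the matrix with entries $(y_i/y_j')\,\partial y_j'/\partial y_i$. Each entry has value at least $-\epsilon$.
\end{proof}

Let $x$ be a regular system of parameters at a smooth closed point of a model of $K$. The \emph{monomial valuation} $\mu$ with weights $\alpha_i\ge0$, not all zero, assigns to a power series $\sum c_\beta x^\beta$ the least $\alpha\cdot\beta$ with $c_\beta\ne0$. Lemma \ref{euler} applies with $\epsilon=0$, so
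\begin{equation}\label{mono}
\kappa_\mu(\eta)=\mu(\eta/\dlog x).
\end{equation}
In particular $\kappa_{\ord_Z}(\eta)=\ord_Z(\eta)+1$ for a prime divisor $Z$ on a normal model. So (\ref{ld}) is the usual log discrepancy for these valuations.

For the rest of this section, $\kk$ has characteristic $p>0$.

\begin{Lemma}\label{degp}
Suppose that $F(x)$ is a purely inseparable extension of degree $p$ of a field $F$, that $v$ is a valuation of $F(x)$, and that $\rho=\sup_{a\in F}v(x-a)$ is finite. Then for $c_0,\ldots,c_{p-1}\in F$,
$$
v\Big(\sum_jc_jx^j\Big)\le\min_jv(c_jx^j)+(p-1)(\rho-v(x)).
$$
\end{Lemma}

\begin{proof}
We work in an algebraic closure of the completion $\hat F$, and write $\sum c_jT^j=c\prod(T-\theta)$ with $c\ne0$. Each root $\theta$ has degree less than $p$ over $\hat F$, so the mean $\overline\theta$ of its conjugates is defined and lies in $\hat F$. The automorphisms over $\hat F$ preserve $v$ and fix $x$. Hence $v(x-\theta)\le v(x-\overline\theta)\le\rho$.

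If $v(\theta)<v(x)$, then $v(x-\theta)=v(\theta)$. So in all cases
$$
v(x-\theta)\le\min\{v(x),v(\theta)\}+\rho-v(x).
$$
Add these inequalities over the roots. By Gauss's lemma,
$$
v(c)+\sum_\theta\min\{v(x),v(\theta)\}=\min_jv(c_jx^j).\qedhere
$$
\end{proof}

A coordinate system $y$ is a $p$-basis of $K$. So for each power $q$ of $p$, the monomials $y^{\alpha/q}$ with $0\le\alpha_i<q$ form a basis $b_q(y)$ of $K^{1/q}$ over $K$. We keep the name of a valuation for its unique extension to $K^{1/q}$.

\begin{Proposition}\label{frob}
Suppose that $\epsilon=\kappa_v(\dlog y)$ is finite. Then
\begin{enumerate}
\item[1)] $v_{b_q(y)}\le v\le v_{b_q(y)}+(1-1/q)\epsilon$ on $K^{1/q}$.
\item[2)] $\Delta_v(b_p(y))=\frac12p^{n-1}(p-1)\,\kappa_v(dy)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $K_i=K^p(y_1,\ldots,y_i)$ and $\rho_i=\sup_{a\in K_{i-1}}v(y_i-a)$. If $y_i'=y_i-a_i$ with $a_i\in K_{i-1}$, then $dy'=dy$. Hence
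$$
\sum_i\rho_i\le\kappa_v(dy)=\epsilon+\sum_iv(y_i).
$$
Apply Lemma \ref{degp} at each step of the tower $K_0\subset\cdots\subset K_n=K$. It shows that in an expansion $a=\sum c_\alpha^py^\alpha$ with $0\le\alpha_i<p$, each term has value at least $v(a)-(p-1)\sum(\rho_i-v(y_i))\ge v(a)-(p-1)\epsilon$. Taking $p$-th roots gives 1) for $q=p$. In the tower $K\subset K^{1/p}\subset\cdots\subset K^{1/q}$, these errors add up to $(1-1/q)\epsilon$. This proves 1).

Given $\epsilon'>0$, choose $y'$ as above with $\sum(\rho_i-v(y_i'))\le\epsilon'$. The fields $K_i$ and the numbers $\rho_i$ are the same for $y'$. So the expansions in the monomials $y'^\alpha$ satisfy the same estimate with $\epsilon'$ in place of $\epsilon$. The derivations $y_i'\,\partial/\partial y_i'$ multiply these monomials by integers. By Lemma \ref{euler}, $\kappa_v(\dlog y')\le n(p-1)\epsilon'$. Letting $\epsilon'\to0$, we obtain $\kappa_v(dy)=\sum\rho_i$.

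The change of basis from $b_p(y)$ to $b_p(y')$ is unitriangular, so $\Delta_v(b_p(y))=\Delta_v(b_p(y'))$. This differs by at most $p^n\epsilon'$ from
$$
\sum_\alpha v(y'^{\alpha/p})=\tfrac12p^{n-1}(p-1)\sum_iv(y_i').
$$
Letting $\epsilon'\to0$ gives 2).
\end{proof}

We recover the following standard formula.

\begin{Corollary}\label{det}
Let $Z$ be a prime divisor of $X$, and let $e$ be a basis of $\cO_{X,Z}^{1/q}$ over $\cO_{X,Z}$. Then
$$
\ord_Z({\det}_e\,b_q(y))=\tfrac12q^{n-1}(q-1)\ord_Z(dy).
$$
\end{Corollary}

\begin{proof}
We may take $e=b_q(x)$, where $x$ is a regular system of parameters at a closed point of $Z$ at which $X$ is smooth. Then $\ord_Z(dx)=0$. Let $\Theta_q$ be the determinant in the statement. The case $q=p$ follows from Proposition \ref{frob}, 2), applied to $x$ and $y$ with $v=\ord_Z$.

The basis $b_{pq}(y)$ consists of the products of the elements of $b_q(y)$ with the $q$-th roots of the elements of $b_p(y)$. Changing the two factors one at a time gives
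$$
\Theta_{pq}=\Theta_q^{p^n}\,{\rm N}_{K^{1/q}/K}(\Theta_p^{1/q})=\Theta_q^{p^n}\Theta_p^{q^{n-1}}.
$$
The corollary follows by induction.
\end{proof}

\section{An estimate which is uniform in the characteristic}\label{SecU}

The characteristic is again arbitrary. Fix a coordinate system $y$. Choose an effective very ample Cartier divisor $D$ on $X$ with the following properties, where $S_m=H^0(X,\cO(mD))\subset K$.
\begin{enumerate}
\item[a)] $\ord_ZD\ge\sum_i|\ord_Zy_i|+|\ord_Z\dlog y|$ for every prime divisor $Z$.
\item[b)] $H^i(X,\cO(mD))=0$ for $i,m\ge1$, and $S=\bigoplus S_m$ is generated in degree one.
\end{enumerate}
By a), the divisors of the $y_i$ and of $dy$ are supported on $D$. Let $\mathcal D$ be the finite set of Weil divisors $D'$ with $0\le D'\le2D$. Choose $m_1\ge1$ such that the sheaves $\cO(-D')$, $D'\in\mathcal D$, are $m_1$-regular with respect to $\cO(D)$ (see \cite[Section 1.8]{La}). We write $A(-D')$ for their stalks at $P$.

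Call a constant \emph{uniform} if it depends only on $n$, $m_1$, $\nu(m_A)$ and the Hilbert polynomials of these sheaves. Let $h$ be a local equation of $D$ at $P$, and put
$$
c=\nu(h)+\sum_i|\nu(y_i)|,\qquad \overline H(\gamma)=\int_{[0,1]^n}H_A\Big(\gamma-\sum_is_i\nu(y_i)\Big)\,ds .
$$

\begin{Proposition}\label{estimate}
There is a uniform constant $C$ with the following property. Let $\gamma\ge0$ and $\vartheta\ge0$. Let $u$ be an additive real function on the divisors supported on $D$, such that
\begin{equation}\label{hyp}
H_{A/A(-D')}(\gamma+c)\le u(D')+\vartheta\quad\mbox{for all }D'\in\mathcal D.
\end{equation}
Put $\mathcal E=C(\vartheta+(1+\gamma+c)^{n-2})$. Then
\begin{equation}\label{U}
\vol(\nu)\gamma^{[n]}\le\overline H(\gamma-\nu(h))+u(D)+\tfrac12u(\dv dy)+\mathcal E .
\end{equation}
If $\kappa_\nu(\dlog y)\le\epsilon<\infty$, then also
\begin{align}
\vol(\nu)(\gamma+\epsilon)^{[n]}&\ge\overline H(\gamma+\nu(h))-u(D)+\tfrac12u(\dv dy)-\mathcal E,\label{L}\\
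\vol(\nu)(\gamma+\epsilon)^{[n]}&\ge\overline H(\gamma-\nu(h)).\label{P}
\end{align}
\end{Proposition}

The proof will be given after Lemma \ref{filter}. Suppose for now that the characteristic is $p>0$. Let $q$ be a power of $p$, let $r=q^n$, and write $b_\alpha=y^{\alpha/q}$. We claim that
\begin{equation}\label{sandwich}
\bigoplus_\alpha\cO(-D)b_\alpha\subset\cO_X^{1/q}\subset\bigoplus_\alpha\cO(D)b_\alpha .
\end{equation}
Since $X$ is normal, it suffices to check this along each prime divisor $Z$. The first inclusion is immediate from a). If $\sum c_\alpha b_\alpha$ is regular along $Z$, then Proposition \ref{frob}, 1) and (\ref{mono}) give
$$
\ord_Zc_\alpha\ge-\ord_Zb_\alpha-(1-1/q)(\ord_Z\dlog y+1)>-\ord_ZD-1 .
$$
As $\ord_Zc_\alpha$ is an integer, the second inclusion follows.

Let $\mathcal N^-$ and $\mathcal N^+$ be the cokernels of the first and second inclusions in (\ref{sandwich}), and let $N^\pm$ be their stalks at $P$. By Corollary \ref{det},
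\begin{equation}\label{divN}
\dv\mathcal N^{\pm}=r\Big(D\mp\tfrac12(1-1/q)\dv dy\Big).
\end{equation}
The next lemma is a version of the inequality of Lemma \ref{weil} whose error is controlled independently of $p$ and $q$.

\begin{Lemma}\label{filter}
There is a uniform constant $C$ such that, for each $q$ and each sign, there are $D_1,\ldots,D_s\in\mathcal D$ with $s\le Cr$, $\sum D_j=\dv\mathcal N^\pm$, and
$$
H_{N^\pm}(\gamma)\le\sum_{j=1}^sH_{A/A(-D_j)}(\gamma)+Cr(1+\gamma)^{n-2}\quad\mbox{for all }\gamma\ge0.
$$
\end{Lemma}

\begin{proof}
In this proof $C$ denotes a uniform constant which may change from line to line. Let $\chi$ be the Hilbert polynomial of $\cO_X$, and let $m_0=n+1$. Define graded $S$-modules $M^\pm$, concentrated in degrees $m\ge m_0$, by
$$
M^-_m=(S_{qm})^{1/q}\Big/\bigoplus_\alpha S_{m-1}b_\alpha,\qquad M^+_m=\Big(\bigoplus_\alpha S_{m+1}b_\alpha\Big)\Big/(S_{qm})^{1/q}.
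$$
Their associated sheaves are $\mathcal N^\pm$. By (\ref{sandwich}), they are killed by the section $1\in S_2$, whose divisor is $2D$.

By b), the sheaf $\cO_X^{1/q}$ is $m_0$-regular, and both modules are generated in degree $m_0$. Also by b),
$$
\dim M_m^-=\chi(qm)-r\chi(m-1),\qquad\dim M_m^+=r\chi(m+1)-\chi(qm).
$$
These are polynomials in $m$ whose coefficients are bounded in absolute value by $Cr$.

Let $M$ be one of the two modules, and let $s=\dim M_{m_0}\le Cr$. Adjoining the elements of a basis of $M_{m_0}$ one at a time, we obtain a filtration of $M$ with quotients $(S/I_j)(-m_0)$, $1\le j\le s$. Let $D_j$ be the divisorial part of the subscheme defined by $I_j$. Then $D_j\in\mathcal D$, $\sum D_j=\dv\mathcal N^\pm$, and
$$
I_j\subset J_j:=\bigoplus_mH^0(X,\cO(mD-D_j)).
$$
We have
$$
\sum_j\dim(J_j/I_j)_m=\dim M_{m+m_0}-\sum_j\dim(S/J_j)_m .
$$
For $m\ge m_1$ the right side is a polynomial in $m$ whose coefficients are bounded in absolute value by $Cr$. Its degree is at most $n-2$, because the sheaves associated to the $J_j/I_j$ are supported in codimension at least two. Hence
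\begin{equation}\label{codim2}
\sum_j\dim(J_j/I_j)_m\le Crm^{n-2}\quad\mbox{for }m\ge m_1.
\end{equation}

Dehomogenize with a section in $S_1$ which does not vanish at $P$. Let $\mathfrak a_j\subset\mathfrak b_j=A(-D_j)$ be the ideals of $A$ defined by $I_j\subset J_j$. By (\ref{sub}),
$$
H_{N^\pm}\le\sum_jH_{A/\mathfrak b_j}+\sum_jH_{\mathfrak b_j/\mathfrak a_j}.
$$
Let $l=\lceil\gamma/\nu(m_A)\rceil$. The space $S_l$ surjects onto $A/m_A^l$, and hence onto $A/\cP_\gamma$. The space $(J_j)_{m_1}$ generates $\mathfrak b_j$. So $(J_j/I_j)_{l+m_1}$ surjects onto $\mathfrak b_j/(\mathfrak a_j+\cP_\gamma\mathfrak b_j)$. The lemma now follows from (\ref{codim2}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{estimate}]
\emph{Step 1: positive characteristic.} Let $w$ be the diagonal norm $\nu_{b_q(y)}$ on $K^{1/q}$. The stalk of (\ref{sandwich}) at $P$ is a chain of lattices $F^-\subset A^{1/q}\subset F^+$, and $w\ge-c$ on $F^+$. By Lemma \ref{pair},
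$$
H_{F^+,w}(\gamma)-H_{N^+}(\gamma+c)\le H_{A^{1/q},w}(\gamma)\le H_{F^-,w}(\gamma)+H_{N^-}(\gamma+c),
$$
and $H_{F^-,w}\le H_{A^{1/q},w}$.

Since $\kk$ is perfect, $H_{A^{1/q},\nu}(\gamma)=H_A(q\gamma)$. We always have $w\le\nu$. If $\kappa_\nu(\dlog y)\le\epsilon$, then $\nu\le w+\epsilon$ by Proposition \ref{frob}. These two facts give, respectively,
$$
H_A(q\gamma)\le H_{A^{1/q},w}(\gamma),\qquad H_{A^{1/q},w}(\gamma)\le H_A(q(\gamma+\epsilon)).
$$
By Lemma \ref{filter} and (\ref{hyp}),
$$
H_{N^\pm}(\gamma+c)\le u(\dv\mathcal N^\pm)+r\mathcal E .
$$
By (\ref{diag}), $H_{F^\pm,w}(\gamma)/r$ is a Riemann sum for the integral $\overline H(\gamma\pm\nu(h))$. Divide by $r$, use (\ref{divN}), and let $q\to\infty$. We obtain (\ref{U}), (\ref{L}) and (\ref{P}).

\smallskip
In the remaining steps the characteristic is zero. Fix a large real number $T$. Apart from the volume, the three inequalities for $\gamma+c\le T$ involve only the following data: the quantities on which uniform constants depend, the multiplicities of $D$ and $\dv dy$, the values of $h$ and of the $y_i$, and the functions $H_A$ and $H_{A/A(-D')}$ on $(-\infty,T]$. We call these the \emph{data up to $T$}.

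We will also use that (\ref{hyp}) can always be satisfied with $u=0$ and $\vartheta=O((1+\gamma)^{n-1})$. For this choice, the right sides of the three inequalities are $\vol(\nu)\gamma^{[n]}+o(\gamma^n)$.

\smallskip
\emph{Step 2: monomial valuations.} Suppose that $\nu$ is monomial in parameters $x$ at a smooth closed point $Q$ of a birational model $Y\to X$. Choose a finitely generated $\ZZ$-subalgebra $\Lambda\subset\kk$ over which $X$, $P$, $Y\to X$, $Q$, $x$, $y$, $h$ and the components of $D$ are defined. By generic flatness, constructibility and semicontinuity, we may localize $\Lambda$ so that every geometric closed fiber has the following properties.
\begin{itemize}
\item The fiber of $X$ is a normal projective variety. The fiber of $Y$ is birational to it and is smooth at $Q$, with parameters $x$.
\item The components of $D$ remain distinct prime divisors, and the divisors of the $y_i$ and of $dy$ keep their multiplicities.
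\item Conditions a) and b) hold. The sheaves $\cO(-D')$ are $m_1$-regular and keep their Hilbert polynomials.
\end{itemize}
Give the fiber the monomial valuation $\nu'$ with the same weights as $\nu$.

After inverting finitely many Taylor coefficients, any finite list of given functions keeps its values. We apply this to $h$, the $y_i$, generators of $m_A$, and $\dlog y/\dlog x$. By (\ref{mono}), $\kappa_{\nu'}(\dlog y)=\kappa_\nu(\dlog y)$.

Choose $l$ with $l\nu(m_A)\ge T$. For $\gamma\le T$, the number $H_A(\gamma)$ is the rank of the family of linear forms on $A/m_A^l$ given by the Taylor coefficients of weight less than $\gamma$. The number $H_A(\gamma)-H_{A/A(-D')}(\gamma)$ is the rank of its restriction to the image of $A(-D')$. Only finitely many families occur. Their ranks cannot increase on a fiber, and they are preserved after inverting finitely many minors.

We have thus found a valuation $\nu'$ in positive characteristic with the same data up to $T$. By Step 1, the three inequalities hold for $\gamma+c\le T$, with $v_T=\vol(\nu')$ in place of $\vol(\nu)$. By (\ref{U}) at $\gamma=1$, the numbers $v_T$ are bounded. Let $v_\infty$ be a limit point of them as $T\to\infty$. The inequalities hold with $v_\infty$ for all $\gamma$. Letting $\gamma\to\infty$ in (\ref{U}) and (\ref{P}), we find that $v_\infty=\vol(\nu)$.

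\smallskip
\emph{Step 3: arbitrary valuations.} Let $\Sigma$ be a finite set of nonzero functions containing $h$, the $y_i$, and generators of $m_A$ and of the finitely many ideals $\cP_\gamma$ with $\gamma\le T$. By Hironaka's theorem there is a smooth projective model $Y\to X$, with a simple normal crossings divisor $E$ which supports the divisors of $dy$ and of the elements of $\Sigma$.

Let $Q$ be a general closed point of the center of $\nu$ on $Y$. Choose parameters $x$ at $Q$ such that $x_1,\ldots,x_s$ define the components of $E$ through $Q$. Let $\mu_T$ be the monomial valuation with weights $\nu(x_i)$ for $i\le s$ and $0$ for $i>s$.

We have $\mu_T\le\nu$ on $\cO_{Y,Q}\supset A$, and $\mu_T=\nu$ on $\Sigma$. So $\mu_T$ dominates $A$, it has the same data up to $T$ as $\nu$, and $\vol(\mu_T)\ge\vol(\nu)$. Put $x'=(x_1,\ldots,x_s,1+x_{s+1},\ldots,1+x_n)$. The function $\dlog y/\dlog x'$ is a unit times a Laurent monomial in $x_1,\ldots,x_s$. By (\ref{mono}),
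$$
\kappa_{\mu_T}(\dlog y)=\nu(\dlog y/\dlog x')\le\kappa_\nu(\dlog y).
$$
By Step 2, the inequalities to be proved hold for $\gamma+c\le T$ with $\vol(\mu_T)$ in place of $\vol(\nu)$. As before, they hold for all $\gamma$ with a limit point $v_\infty\ge\vol(\nu)$ of these volumes. Letting $\gamma\to\infty$ in (\ref{U}) gives $v_\infty\le\vol(\nu)$.
\end{proof}

\begin{Remark}
Suppose that $A$ is regular of characteristic zero, and let $\eta$ generate $\Omega^n_{A/\kk}$. If $E$ is chosen in Step 3 to support also the divisor of $\eta$, the same argument gives
$$
\nu(\eta/\dlog y)\le\kappa_{\mu_T}(\eta)\le\kappa_\nu(\eta).
$$
So $\ld(\nu)$ is the supremum of the log discrepancies of the monomial retractions of $\nu$, which is the definition of \cite{JM}.
\end{Remark}

\section{The Riemann--Roch theorem for a valuation}\label{SecRR}

\begin{Theorem}\label{ThmRR}
Suppose that $A$ is the local ring of a closed point on a normal variety of dimension $n\ge2$ over an algebraically closed field of any characteristic, and that $\nu$ is a real valuation of its quotient field which dominates $A$. Let $g$ be the positive generator of $G_\nu$ if $\nu$ is discrete, and let $g=0$ otherwise.
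\begin{enumerate}
\item[1)] If $\kappa_\nu$ is finite, then $\vol(\nu)>0$.
\item[2)] If $\vol(\nu)>0$, then
$$
\lim_{\gamma\to\infty}\frac{\ell(A/\cP_\gamma)-\vol(\nu)\,\gamma^n/n!}{\vol(\nu)\,\gamma^{n-1}/(n-1)!}=\frac{\ld(\nu)-g}{2}\quad\mbox{in }\RR\cup\{+\infty\}.
$$
Here $\gamma$ runs through $\RR$ if $g=0$, and through $g\ZZ$ if $g>0$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Statement 1) follows from (\ref{P}), whose right side is positive for large $\gamma$.

We now prove 2). Put $V=\vol(\nu)$, and let $R(\gamma)$ be the quotient in the statement. For a coordinate system $y$, put
$$
a(y)=-\nu(\dv\dlog y)=\nu(\eta/\dlog y)-\nu(\dv\eta).
$$
Then $\sup_ya(y)=\ld(\nu)$. If this is finite, then $\kappa_\nu(\dlog y)=\ld(\nu)-a(y)$.

The supremum can be taken over those $y$ for which some $\nu(y_i)$ is not zero. To see this, suppose that all $\nu(y_i)$ vanish. Take $0\ne x\in m_A$ and write $dx/x=\sum c_i\,dy_i/y_i$. Replacing $y_1$ with $x$ multiplies $\dlog y$ by $c_1$, and replacing it with $xy_1$ multiplies $\dlog y$ by $1+c_1$. One of these two factors has value at most $0$, and that replacement does not decrease $a(y)$.

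Fix such a $y$, and choose $D$ and $h$ as in Section \ref{SecU}. We claim that
\begin{equation}\label{mean}
\overline H(\gamma\pm\nu(h))=H_A(\gamma)+V\Big(\pm\nu(h)-\tfrac12\sum_i\nu(y_i)+\tfrac g2\Big)\gamma^{[n-1]}+o(\gamma^{n-1}).
\end{equation}
If $g=0$, this follows by integrating the formula of Lemma \ref{incr}. If $g>0$ and $\gamma\in g\ZZ$, then $H_A(\gamma+\tau)=H_A(\gamma+g\lceil\tau/g\rceil)$. For $s\in[0,1]^n$, the number $\tau=\pm\nu(h)-\sum s_i\nu(y_i)$ is uniformly distributed modulo $g$, because some $\nu(y_i)$ is a nonzero multiple of $g$. So the mean of $g\lceil\tau/g\rceil-\tau$ is $g/2$, and (\ref{mean}) again follows from Lemma \ref{incr}.

By Lemma \ref{weil}, condition (\ref{hyp}) holds with $u=\gamma^{[n-1]}\sigma$ and $\vartheta=o(\gamma^{n-1})$. The same lemma gives
$$
\sigma(D)=V\nu(h),\qquad \sigma(\dv dy)=V\Big(\sum_i\nu(y_i)-a(y)\Big).
$$
By (\ref{mean}), the right sides of (\ref{U}) and (\ref{L}) are therefore both equal to
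$$
H_A(\gamma)-\tfrac12V(a(y)-g)\gamma^{[n-1]}+o(\gamma^{n-1}).
$$
From (\ref{U}) we obtain
$$
\liminf R(\gamma)\ge\tfrac12(a(y)-g).
$$
If $\ld(\nu)$ is finite, then (\ref{L}) with $\epsilon=\ld(\nu)-a(y)$ gives
$$
\limsup R(\gamma)\le\tfrac12(a(y)-g)+\ld(\nu)-a(y).
$$
The function $R$ does not depend on $y$. Letting $a(y)$ tend to $\ld(\nu)$ proves 2).
\end{proof}

\begin{Corollary}
In a given dimension, the log discrepancy of $\nu$ depends only on the Hilbert function of $\gr_\nu(A)$. In particular, two rational valuations with the same semigroup, centered at closed points of normal varieties of the same dimension, have the same log discrepancy. This is so even if the two ground fields have different characteristics.
\end{Corollary}

\begin{proof}
The Hilbert function determines $G_\nu$, and together with $n$ it determines the volume. If the volume is zero, then $\ld(\nu)=+\infty$ by 1) of Theorem \ref{ThmRR}. Otherwise $\ld(\nu)$ is given by 2).
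\end{proof}

\section{Examples}\label{SecEx}

In this section $\kk$ is an algebraically closed field. We first read off the defect and the different of the extension of Cutkosky and Piltant \cite[Theorem 7.38]{CP} from its semigroups.

\begin{Example}
Suppose that $\kk$ has characteristic $p>0$. Let $A=\kk[u,v]_{(u,v)}$, $f(z)=z^p+uz^{p-1}-u$ and $B=A[z]/(f(z))$. Let $\nu$ be the valuation of \cite[Section 9]{CMT}, and let $\omega$ be its unique extension. The value groups are equal, but the semigroups have index $p$ in the sense of (\ref{I1}), and
$$
d(\omega/\nu)=\frac{(p-1)(p^4-2)}{p(p^4-1)}.
$$
\end{Example}

We use the generating sequences recalled in \cite[Section 11]{CMT}. The generators of $S^A(\nu)$ are $\beta_0=1$, $\beta_1=p^{-2}$ and $\beta_{j+1}=p^2\beta_j+p^{-2j-2}$ for $j\ge1$. Each value has a unique expansion in which the coefficients of the $\beta_j$, $j\ge1$, are less than $p^2$. The generators of $S^B(\omega)$ are $\beta_j/p$ for $j$ even and $\beta_j$ for $j$ odd. The corresponding bounds, for $j\ge1$, are $p^3$ and $p$. With $\phi(\beta)=1-e^{-t\beta}$, we get
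$$
\frac{Q_{B,\omega}}{Q_{A,\nu}}=\frac{\phi(1)}{\phi(1/p)}\prod_{j\ {\rm odd}}\frac{\phi(p\beta_j)\,\phi(\beta_{j+1})}{\phi(\beta_{j+1}/p)\,\phi(p^2\beta_j)}.
$$
The function $\log((1-e^{-s})/s)$ has a bounded derivative on $[0,\infty)$, equal to $-1/2$ at $0$. By dominated convergence,
$$
\frac{Q_{B,\omega}}{Q_{A,\nu}}=p\Big(1-\frac t2\Big(1-\frac1p\Big)\big(1+p^{-4}+p^{-8}+\cdots\big)+o(t)\Big).
$$
Since $\omega(f'(z))=2(p-1)/p$, formula (\ref{I2}) gives the stated different. It is positive, in agreement with the theorem of ElHitti and Ghezzi \cite{EG} that this extension is dependent.

\begin{Example}
If the extension of $\nu$ is not unique, the birational extension in Theorem \ref{ThmHyp} cannot be omitted.
\end{Example}

Suppose that the characteristic is not $2$. Let $A=\kk[x,y]_{(x,y)}$, and let $\nu$ be the monomial valuation with $\nu(x)=1$ and $\nu(y)=b$, where $b>1$ is irrational. The polynomial $f(z)=z^2-x^2-y^2$ splits over $\hat K$, so $ef\delta=1$. Choose $\omega$ with $\omega(z+x)=1$ and $\omega(z-x)=2b-1$. The ring $B=A[z]/(f(z))$ is toric, with equation $(z+x)(z-x)=y^2$, and its semigroup is generated by $1$, $b$ and $2b-1$. So $\vol(\omega)=2/(2b-1)$, while $\vol(\nu)=1/b$. The ratio of the Hilbert functions tends to the irrational number $2b/(2b-1)$.

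\begin{Example}\label{ExRank}
The graded rings need not detect the defect if the extension is inseparable, or if the valuation has rank two. In both cases it can happen that $\gr_\nu(A)=\gr_\omega(B)$ and $\delta(\omega/\nu)=p$.
\end{Example}

Suppose that the characteristic is $p>0$, and let $s(x)\in x\kk[[x]]$ be transcendental over $\kk(x)$. The substitution $z\mapsto s(x)$ defines a discrete valuation $\overline\omega$ of $\kk(x,z)$. Its graded rings on $\kk[x,z^p]_{(x,z^p)}$ and on $\kk[x,z]_{(x,z)}$ are both the polynomial ring in the initial form of $x$, and the defect is $p$. This is the example of F.~K.~Schmidt; see \cite[Example 8.3]{CMT}.

Now let $A=\kk[x,y,w]_{(x,y,w)}$ and $B=A[z]/(z^p-wz-y)=\kk[x,z,w]_{(x,z,w)}$. This extension is separable. Let $\omega$ be the composite of the $w$-adic valuation with $\overline\omega$, and let $\nu$ be its restriction. The extension of the residue fields of the $w$-adic valuations is $\kk(x,z^p)\subset\kk(x,z)$, which is purely inseparable of degree $p$. So $\omega$ is the unique extension of $\nu$. Both graded rings are the polynomial ring in the initial forms of $w$ and $x$. Hence $e=f=1$ and $\delta(\omega/\nu)=p$.

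\end{document}
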